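\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UN}{\mathrm{U}}
\newcommand{\ym}{\mu_{\mathrm{YM}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bw}{\boldsymbol{\omega}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Dynamical approach to the Aoki phase of lattice QCD}
\author{Claude}
\date{Autonomous unpublished manuscript}

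\begin{document}

\begin{abstract}
We prove that four-dimensional lattice QCD with Wilson quarks has the symmetry-broken phase predicted by Aoki in 1984. The results hold for $G\in\{\SU(N),\UN(N)\}$ with $N$ large but finite, in the 't~Hooft regime, and for every hopping parameter above the predicted threshold $1/4$. For one flavor, or several flavors of distinct masses, parity is spontaneously broken at Wilson parameter $r=1$. For two flavors of equal mass and $r$ slightly below $1$, parity and flavor are broken by a condensate of order $N$. We control the gauge field through the Langevin dynamics of slab $\sigma$-models, following the proof of area law in \cite{CNS}, and the quarks through reflection positivity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cao, Nissim and Sheffield \cite{CNS} recently proved area law for pure lattice Yang--Mills theory in the 't~Hooft regime. As in \cite{DF}, they condition on all edges except those in one direction, which leaves independent $\sigma$-models on slabs. They then use the method of \cite{SZZ} to show that the curvature of $\SU(N)$ makes the Langevin dynamics of these models contract, whatever the conditioning. We apply this idea to a question about dynamical quarks.

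Wilson's discretization of quarks breaks chiral symmetry explicitly, so it is not clear why it should produce massless pions. Aoki \cite{A84,A86} proposed that, beyond a critical hopping parameter $\kappa_c$, a pseudoscalar condensate forms. With one flavor this breaks parity. With two flavors of equal mass it also breaks flavor symmetry, and the charged pions are Goldstone bosons. A saddle point computation at $N=\infty$ and $\beta=0$ gives $\kappa_c=1/4$ and an explicit condensate. This \emph{Aoki phase} is now a standard part of lattice QCD (see \cite{ShS,BS}), although it breaks the very symmetries that the Vafa--Witten arguments \cite{VW} protect in the continuum. To our knowledge its existence in four dimensions has not been proved for any finite $N$, even at $\beta=0$.

\begin{remark}
The closest rigorous work concerns other models. Salmhofer and Seiler \cite{SS} proved chiral long-range order for staggered quarks at $\beta=0$, for $\UN(N)$ with $N\le4$ in dimension at least four; see also \cite{T} for the associated dimer model. Salmhofer \cite{S} identified the two-dimensional $\UN(1)$ theory with Wilson fermions at $\beta=0$ with an eight-vertex model. Discrete chiral symmetry breaking in four-fermion models without a gauge field is proved in \cite{GK,FG}.
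\end{remark}

We turn to the model. Let $\Lambda=(\Z/L\Z)^4$ with $L\ge4$ even, let $G\in\{\SU(N),\UN(N)\}$, and let $\beta\geq 0$. The gauge field $Q_{xy}=Q_{yx}^{-1}\in G$ is weighted by the probability measure
\[
d\ym(Q)\propto\exp\Big(N\beta\sum_{p}\re\Tr Q_p\Big)dQ,
\]
where each plaquette is counted once. Let $\gamma_1,\dots,\gamma_5$ be anticommuting Hermitian $4\times4$ matrices with square $1$, and put $\gamma_{\pm e_\mu}=\pm\gamma_\mu$.

\begin{definition}[Wilson quarks]
Let $0<r\le1$ and $M=\operatorname{diag}(M_1,\dots,M_{N_f})$. The Wilson--Dirac operator acts on fields with values in $\C^N\otimes\C^4\otimes\C^{N_f}$ (color, spin, flavor), antiperiodic in every direction, by
\[
(D\psi)_x=M\psi_x-\frac12\sum_{e=\pm e_\mu}(r-\gamma_e)Q_{x,x+e}\psi_{x+e}.
\]
Correlations of quark bilinears are generated by
\[
\big\langle e^{\bar\psi W\psi}\big\rangle=\int\det(D-W)\,d\ym\Big/\int\det D\,d\ym .
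\]
\end{definition}

The hopping parameter of flavor $i$ is $1/(2M_i)$, so the predicted phase is $0<M_i<2$. \emph{We assume throughout that all $M_i$ lie in this interval.} The denominator above is then positive by Proposition \ref{prop:RP}.

Regard $x_1$ as time. The pseudoscalar density of the first flavor on the edge $(x,x+e_1)$ is
\[
\pi_x=\bar\psi^1_x\,i\gamma_5\tfrac{1+\gamma_1}2\psi^1_x+\bar\psi^1_{x+e_1}i\gamma_5\tfrac{1-\gamma_1}2\psi^1_{x+e_1}.
\]
It is odd under parity, so $\langle\pi_x\rangle=0$. Aoki's value for the condensate per color is
\[
\pp=\frac{8\sqrt{3(4-M_1^2)}}{16-M_1^2}.
\]

\begin{theorem}[Parity breaking]\label{thm:parity}
Let $r=1$, $N_f\ge1$, and let the $M_i$ be distinct. For every $\varepsilon>0$ there is $\delta=\delta(M,\varepsilon)>0$ such that, if $\beta\le\delta$ and $N\ge1/\delta$, then for all $L$ and all $x\ne y$ with $x_1=y_1=0$,
\[
\big|N^{-2}\langle\pi_x\pi_y\rangle-\pp^2\big|\le\varepsilon .
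\]
\end{theorem}

For two flavors of equal mass the flavor symmetry is nonabelian. Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices in flavor space, let $\tau_0=1$, and set
\[
f(h)=\frac1{|\Lambda|}\log\int\det(D-ih\gamma_5\tau_3)\,d\ym .
\]
Then $f'(h)$ is the expectation of $\bar\psi_0\, i\gamma_5\tau_3\psi_0$ in the external field $h$. The quantity $f''(0)/|\Lambda|$ is the spatial average of the corresponding two-point function at zero field.

\begin{theorem}[Parity and flavor breaking]\label{thm:flavor}
Let $N_f=2$ and $M_1=M_2$. There is $\delta=\delta(M)>0$ such that, if $\beta\le\delta$, $1-\delta\le r<1$ and $N\ge\delta^{-1}(1-r)^{-2}$, then for all $L$ we have $f''(0)/|\Lambda|\ge\delta N^2$ and
\[
\delta N\le f'(h)\le8N\qquad\text{for }|\Lambda|^{-1}\le h\le\delta(1-r)^2 .
\]
In particular $\liminf_{h\downarrow0}\liminf_{L\to\infty}f'(h)\ge\delta N$.
\end{theorem}

\begin{remark}
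In Theorem \ref{thm:flavor} write $\gamma_5D=H\oplus H$, with $H$ Hermitian. The determinant defining $f$ is $\det(H^2+h^2)$, so
\[
\sum_y\big\langle\|(H-ih)^{-1}_{0y}\|_2^2\big\rangle_h=\frac{f'(h)}{2h}.
\]
The summand is the charged pion propagator. It therefore has no summable bound uniform in $h$ and $L$, which is the sense in which the pions are massless.
\end{remark}

\begin{remark}
The volume tends to infinity at fixed $N$, and the range of $\beta$ does not depend on $N$. The threshold on $N$ is not explicit, and we make no claim about $N=3$. Two flavors of equal mass at exactly $r=1$ are also not covered, because our infrared bound degenerates there.
\end{remark}

Section \ref{sec:RP} sets up reflection positivity. Section \ref{sec:reduction} deduces both theorems from a statement about local order. Section \ref{sec:local} reduces that statement to two estimates on the gauge field, which are proved with slab $\sigma$-models in Section \ref{sec:sigma}. Constants $C$ may depend on $M$ and on fixed matrices, but not on $N,L,\beta,r$.

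\begin{remark}
Reflection positivity for lattice gauge theory goes back to \cite{OS}. We use chessboard estimates and Gaussian domination as in \cite{FSS,FILS}, and a Peierls argument as in \cite{FL}. Combining chessboard estimates with a classical limit is the strategy of \cite{BCS} for large quantum spins. The spin rotation below is from \cite{KS}, and complex Langevin dynamics is due to Parisi \cite{P} and Klauder.
\end{remark}

\section{Reflection Positivity}\label{sec:RP}

Let $V=\C^4\otimes\C^{N_f}$ and $n=\dim V$. Give the edge $\{x,x+e_\mu\}$ the \emph{label} $(\mu,(-1)^{x_\mu})$. Every site meets one edge of each of the eight labels, and reflections in planes between sites preserve labels. For $j=(\mu,\pm)$ put
\[
\Pi_j=\tfrac12(1\pm\gamma_\mu),\qquad b_j=\big(\tfrac12(1\pm r\gamma_\mu)\big)^{1/2}.
\]
Let $\alpha_\mu=i\gamma_5\gamma_\mu$ and conjugate $i\gamma_5D$ by $\alpha_1^{x_1}\cdots\alpha_4^{x_4}$ at each site $x$. We have $-i\gamma_5(r-\gamma_\mu)=(1+r\gamma_\mu)\alpha_\mu$. Moreover $\alpha_\mu$ anticommutes with $\gamma_5$, $\gamma_\mu$ and the other $\alpha_\nu$, and commutes with the other $\gamma_\nu$. The resulting matrix has determinant $\det D$ and entries
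\begin{equation}\label{eq:staggered}
\cD_{xx}=(-1)^{x_1+\dots+x_4}\,iM\gamma_5,\qquad \cD_{xy}=\eta_{xy}b_j^2Q_{xy},
\end{equation}
where $j$ is the label of $xy$. The signs $\eta_{xy}=-\eta_{yx}$ have product $-1$ around each plaquette and each straight loop winding once. Any two sign systems with these properties differ by conjugation with a diagonal sign matrix, so we may use any of them.

Let $\cF=\bigwedge(\C^N\otimes(V\oplus V))$. For a matrix $g$ we write $\Gamma(g)$ for its action on the exterior algebra, and $d\Gamma$ for the derivative of $\Gamma$. Let $\mathcal C=-\sum d\Gamma(X_\alpha)^2$ be the color Casimir, with $X_\alpha$ a Hilbert--Schmidt orthonormal basis of $\mathfrak{su}(N)$.

Given $\vartheta\in(0,1)$, let $\Theta=\mathbf 1\{\mathcal C\ge\vartheta N^2\}$. Then $\Theta=\int_{\SU(N)}\chi(g)\Gamma(g)dg$, where $\chi$ is the sum of $(\dim R)\overline{\Tr R}$ over the inequivalent irreducible representations $R$ in the range of $\Theta$. Since $\cF$ is self-dual, $\chi$ is real and invariant under inversion. Also $\chi*\chi=\chi$ and $\|\chi\|_{1}\le\|\chi\|_2\le\dim\cF=4^{nN}$. To \emph{filter} a function $F$ at an edge $e$ means to replace $F(Q_e)$ by $\int\chi(g)F(gQ_e)dg$. This preserves gauge invariance.

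\begin{definition}
A \emph{datum} $\omega=(a,(u_j,v_j)_j)$ consists of matrices on $V$ and a set of marked labels, empty unless stated otherwise. Put $\omega^*=(a^*,(v_j^*,u_j^*)_j)$, with the same marks. To \emph{modify} $\omega$ at $j$ by $(t,p,q)$ is to replace $(a,u_j,v_j)$ by $(a+u_jtv_j,\,u_jp,\,qv_j)$.

A \emph{configuration} $\bw$ assigns a datum $\omega_x$ to each site. To each edge $e=xy$ it assigns $\lambda_e\in[0,1]$ and Hermitian matrices $t_{xy}$ and $t_{yx}=\pm t_{xy}$ on $V$. The edge is \emph{plain} if $\lambda_e=1$ and $t_{xy}=0$. Writing $u_{xy},v_{xy}$ for the matrices of $\omega_x$ at the label of $xy$, set
\[
\cD_{xx}=a_x+\sum_{y\sim x}u_{xy}t_{xy}v_{xy},\qquad \cD_{xy}=\lambda_e\eta_{xy}u_{xy}Q_{xy}v_{yx}.
\]
Let $Z(\bw)$ be the $\ym$-integral of $\det\cD$, filtered at each edge that is marked at one or both ends. Let $z(\omega)^{|\Lambda|}$ be the value of $Z$ for the \emph{periodic} configuration with $\omega$ at even sites, $\omega^*$ at odd sites, and plain edges.
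\end{definition}

The model \eqref{eq:staggered} is periodic with datum $\omega_r=(iM\gamma_5,(b_j,b_j)_j)$. We write $Z$ for its partition function. If $t_{xy}$ has eigenvalues $t_i$, the \emph{cost} of the edge is
\[
w_e=\prod_{i=1}^n\Big\|\mat{1}{\pm t_i}{t_i}{\lambda_e^2\pm t_i^2}\Big\|^N .
\]
Computing these norms, with $t=t_{xy}$, gives
\begin{equation}\label{eq:cost}
w_e\le\begin{cases}\exp(\frac N2\Tr t^2),&\lambda_e=1,\ t_{yx}=-t,\\ \exp(N\Tr|t|),&\lambda_e=1,\ t_{yx}=t,\\ \det(1+t^2)^N,&\lambda_e=0,\ t_{yx}=t.\end{cases}
\end{equation}
Finally, let $\cE$ be the set of edges $(x,x+e_1)$ with $x_1=0$, and put
\[
T(t,p,q)=\mat{q^{-1}}{0}{tq^{-1}}{p}.
\]

\begin{prop}\label{prop:RP}
\textup{(a)} Periodic configurations have $Z(\bw)\ge0$, and $z(\omega)=z(\omega^*)$. For every configuration,
\begin{equation}\label{eq:chess}
|Z(\bw)|\le\prod_ew_e\prod_xz(\omega_x).
\end{equation}
\textup{(b)} We have $Z>0$, and there is a state $\varrho$ on $\bigotimes_{e\in\cE}\cF$ with the following property. Let $\cE_1,\cE_2\subset\cE$ be disjoint. For each $e=(x,x+e_1)\in\cE_1$, modify the model at the label of $e$, by $(t_e,p_e,q_e)$ at $x$ and by $(t_e^*,q_e^*,p_e^*)$ at $x+e_1$. Mark each edge of $\cE_2$ at one end. With $T_e=T(t_e,p_e,q_e)$, the new configuration satisfies
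\begin{equation}\label{eq:state}
\frac{Z(\bw)}Z=\varrho\Big(\prod_{e\in\cE_1}|\det q_e|^{2N}\Gamma_e(T_eT_e^*)\prod_{e\in\cE_2}\Theta_e\Big).
\end{equation}
\end{prop}

\begin{proof}
Let $\theta$ be a reflection in a plane between sites, exchanging halves $\Lambda_\pm$. The crossing edges form a matching, so by gauge invariance we may set $Q=1$ on them. We may also choose $\eta_{x,\theta x}=1$ on crossing edges with $x\in\Lambda_+$, and $\eta_{\theta x,\theta y}=-\eta_{xy}$ for $x,y\in\Lambda_+$. This choice has the required products around plaquettes and winding loops.

Let $\bw^\pm$ agree with $\bw$ on $\Lambda_\pm$, have $\omega_{\theta x}=\omega_x^*$ and reflected edge data, and be plain on the crossing edges. Suppose first that these edges are plain in $\bw$. Then
\[
\cD=\mat{X}{uu'^*}{-v'^*v}{X'^*}.
\]
Here $X$ is the $\Lambda_+$ block, and $u,v$ collect the matrices $u_{x,\theta x},v_{x,\theta x}$. The triple $(X',u',v')$ is built in the same way from $\bw^-$ and the reflected gauge field. Put $\xi=vX^{-1}u$, and let $\Psi$ be $\det X$ times the row vector of maximal minors of $[1,\xi]$. By Jacobi's formula, $\Psi$ is a polynomial in $X$. The Schur complement and Cauchy--Binet formulas give
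\[
\det\cD=\det X\,\overline{\det X'}\,\det(1+\xi\xi'^*)=\Psi\Psi'^* .
\]
We view $\Psi$ in the tensor product of one copy of $\cF$ per crossing edge.

Modifications $(t,p,q)$ at the $\Lambda_+$ ends of crossing edges multiply $\det X$ by $\det(1+\xi t)$ and replace $\xi$ by $q(1+\xi t)^{-1}\xi p$. Since $[1,\xi]T=[(1+\xi t)q^{-1},\xi p]$, each one acts by
\begin{equation}\label{eq:Psi}
\Psi\mapsto(\det q)^N\,\Psi\,\Gamma_e(T(t,p,q)).
\end{equation}
Likewise, setting $Q_e=g\in\SU(N)$ inserts $\Gamma_e(g)$, so filtering a crossing edge inserts $\Theta_e$. This projection commutes with the operators in \eqref{eq:Psi}, and we absorb it into each side that carries the mark. Filters on other edges act on $\Psi$ or $\Psi'$ alone.

By \eqref{eq:Psi}, a crossing edge with general data $(\lambda,t,\pm t)$ inserts
\[
\lambda^{nN}\,\Gamma_e\Big(\lambda^{-1}\mat{1}{\pm t}{t}{\lambda^2\pm t^2}\Big).
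\]
The argument of $\Gamma_e$ is a direct sum of $2\times2$ blocks of determinant one, so this operator has norm $w_e$. The case $\lambda=0$ follows by continuity.

The crossing plaquettes contribute $\exp(N\beta\sum_e\re\Tr Q_eQ_{\theta e}^*)$. Since $\beta\ge0$, expanding the exponential writes this as $\sum_\alpha g_\alpha(Q)g_\alpha(\theta Q)$, where the $g_\alpha$ are real functions of the field in $\Lambda_+$. Integrating over each half gives
\begin{equation}\label{eq:gram}
Z(\bw)=\sum_\alpha\Psi_\alpha O\Psi_\alpha'^*,\qquad Z(\bw^+)=\sum_\alpha|\Psi_\alpha|^2,\qquad Z(\bw^-)=\sum_\alpha|\Psi'_\alpha|^2,
\end{equation}
where $\|O\|$ is the product of the crossing costs. This shows positivity for periodic configurations. Replacing every datum by its star replaces $\cD$ by $\cD^*$ with $\eta$ reversed, so $z(\omega)=z(\omega^*)$.

Fix $\epsilon>0$ and let $R(\bw)=|Z(\bw)|/\big(\prod w_e\prod(z(\omega_x)+\epsilon)\big)$. By Cauchy--Schwarz, $R(\bw)^2\le R(\bw^+)R(\bw^-)$. Maximize $R$ over the finitely many configurations built from the given data, their stars and reversals, and plain edges. If $\bw$ is a maximizer, so are $\bw^\pm$. Starting from one site and reflecting in faces, we can repeatedly double a box on which a maximizer is periodic with plain internal edges. In each direction we finish from a box of side $L/2$. Hence some maximizer is periodic, and $R\le1$. Letting $\epsilon\to0$ proves (a).

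Taking all $\lambda_e=0$ and $t_{xy}=0$ in \eqref{eq:chess} shows $Z>0$. Define $\varrho(O)=Z^{-1}\sum_\alpha\Psi_\alpha O\Psi_\alpha^*$, using the plane through $\cE$. Then \eqref{eq:state} follows from \eqref{eq:Psi} and \eqref{eq:gram}.
\end{proof}

\section{Local Order Implies Symmetry Breaking}\label{sec:reduction}

Define positive diagonal flavor matrices by
\[
\phi^2=\frac{4-M^2}{12},\qquad c=(1+\phi^2)^{-1/2},\qquad s=\phi c .
\]
They satisfy $s^2+c^2=1$, $M^2+16\phi^2=4c^{-2}$ and $\pp=4s_1c_1$. Let $\cK$ be the real space of Hermitian flavor matrices commuting with $M$. The edges of $\cE$ have label $(1,+)$, and we write $\Pi=\Pi_{(1,+)}$. For $m\in\cK$ put
\[
P(m)=\mat{1-s^2\Pi}{m\Pi}{m\Pi}{s^2\Pi}.
\]
For Hermitian $B$ on $V\oplus V$ let $E(B)=d\Gamma(1\otimes B)$, so that $\|E(B)\|\le CN$. For a Hermitian flavor matrix $\tau$ and real $t$, let
\[
Y(\tau)=E\mat{0}{\Pi\tau}{\Pi\tau}{0},\qquad O(t,\tau)=\Gamma(TT^*)\quad\text{with } T=T(t\Pi\tau,1,1).
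\]
Then $\partial_tO(0,\tau)=Y(\tau)$. Tensor powers preserve the order of positive matrices, hence so does $\Gamma$. Consequently, for positive matrices $g(t)=1+tB+O(t^2)$ and small $|t|$,
\begin{equation}\label{eq:monotone}
e^{tE(B)}\le e^{Ct^2N}\,\Gamma(g(t)).
\end{equation}

\begin{definition}
A \emph{defect} $\Delta$ is the square of a fixed self-adjoint polynomial in operators $E(B)/N$ which vanishes under the substitution $E(B)/N\mapsto\Tr BP(scJ)$ for every unitary $J\in\cK$.
\end{definition}

This substitution sends $Y(\tau)/N$ to $4\Tr(\tau scJ)$, with the trace over flavor.

\begin{prop}[Local order]\label{prop:local}
Fix a defect $\Delta$, a Hermitian $\tau$ and $\epsilon>0$. There is $\delta>0$ such that the following holds for all $L$ when $\beta,1/N,1-r\le\delta$. For any $k$ edges of $\cE$ and $k'$ pairs of neighboring edges of $\cE$, with all these edges distinct,
\[
\varrho\Big(\prod_e\Delta_e\prod_{\{e,e'\}}\mathbf 1\{|Y_e(\tau)-Y_{e'}(\tau)|\ge\epsilon N\}\Big)\le\epsilon^{k+k'} .
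\]
\end{prop}

We postpone the proof and first derive the two theorems.

\begin{proof}[Proof of Theorem \ref{thm:parity}]
Let $\tau$ project onto the first flavor. The operators $Y_e=Y_e(\tau)$ commute, so under $\varrho$ they are random variables indexed by a three-dimensional torus. The spin rotation turns both spin projections in $\pi_x$ into $\Pi$. Differentiating \eqref{eq:state} therefore gives $\langle\pi_x\pi_y\rangle=\varrho(Y_eY_{e'})$ for the corresponding edges.

Since the masses are distinct, a unitary $J\in\cK$ is a diagonal sign matrix. Hence $\Delta=(Y^2/N^2-\pp^2)^2$ is a defect. If $Y_e$ and $Y_{e'}$ have different signs, then either one of them is smaller than $\pp N/2$ in modulus, or $|Y_e-Y_{e'}|\ge\pp N$. For $\epsilon\le\pp$, the indicator of disagreement is thus at most
\[
C\Delta_e+C\Delta_{e'}+\mathbf 1\{|Y_e-Y_{e'}|\ge\epsilon N\}.
\]
By Proposition \ref{prop:local}, any $k$ disjoint neighboring pairs all disagree with probability at most $(C\epsilon)^k$.

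Suppose two points of a coordinate two-torus have different signs. Then some dual circuit crosses only disagreeing pairs, and either surrounds one of the points or winds around the torus. There are at most $C\ell^23^\ell$ such circuits of length $\ell$, and each crosses at least $\ell/7$ disjoint pairs. So the probability of disagreement is at most $\sum_{\ell\ge4}C\ell^23^\ell(C\epsilon)^{\ell/7}$, which tends to $0$ with $\epsilon$. Any two edges of $\cE$ are linked through two coordinate two-tori. Together with $\varrho(\Delta_e)\le\epsilon$ and $|Y_e|\le CN$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flavor}]
Here $s,c$ are scalars. For a real function $h$ on $\Lambda$, let $Z(h)=\int|\det(iH+h)|^2d\ym$. This is the partition function with $h_x\tau_3$ added to $a_x$.

\emph{A lower bound.} Let $w=\mathbf 1_{\{0,e_1\}}$, and work on the edge $(0,e_1)$. By \eqref{eq:state} there is a matrix $0\le W\le w$ such that
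\[
Z\varrho(O(t,\tau_a))=\begin{cases}\int|\det(iH+tW)|^2d\ym,&a=1,2,3,\\ \int\det(iH+tW)^2d\ym,&a=0.\end{cases}
\]
We have $O(t,\tau_a)+O(-t,\tau_a)=2+t^2(Y(\tau_a)^2+R)+O(t^4)$, where $R=E(\operatorname{diag}(-\Pi,\Pi))$ does not depend on $a$. Therefore $\varrho(Y(\tau_a)^2)\le\varrho(Y(\tau_3)^2)$ for $a=0,1,2$.

Since $\sum_{a=0}^3(\Tr\tau_aJ)^2=4$, the square of $N^{-2}\sum_aY(\tau_a)^2-64s^2c^2$ is a defect. For small $\delta$, Proposition \ref{prop:local} gives $\varrho(Y(\tau_3)^2)\ge(scN)^2$.

The function $|\det(iH+W)|$ increases with $W\ge0$, because $(iH+W)^{-1}$ has nonnegative Hermitian part. Also $\varrho(O(t,\tau_3))$ is even in $t$. Using \eqref{eq:monotone} and the convexity of $\cosh\sqrt{\,\cdot\,}$, we obtain for small $t>0$
\begin{equation}\label{eq:gain}
Z(tw)/Z\ge\varrho(O(t,\tau_3))\ge e^{-Ct^2N}\cosh(sctN).
\end{equation}

\emph{An upper bound.} Let $\mathcal G$ be the inverse of the positive graph Laplacian on mean-zero functions, extended by zero on constants. In four dimensions $\mathcal G(0,0)\le C$. Given $h'$ with $\sum h'_x=2t$, put $g=\mathcal G(tw-h')$. Add $h'_x\tau_3$ to $a_x$, and take $t_{xy}=(g_x-g_y)b_j^{-2}\tau_3$. This is possible because $r<1$. The resulting configuration has partition function $Z(tw)$. By \eqref{eq:cost} and \eqref{eq:chess},
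\begin{equation}\label{eq:IR}
\log\frac{Z(tw)}Z\le\frac{16N}{(1-r)^2}\big\langle tw-h',\mathcal G(tw-h')\big\rangle+\sum_x\big(f(h'_x)-f(0)\big).
\end{equation}

\emph{Conclusion.} Take $h'$ constant and compare \eqref{eq:gain} and \eqref{eq:IR} at order $t^2$. This gives $2f''(0)/|\Lambda|\ge(scN)^2/2-CN(1-r)^{-2}$, which is the first claim.

Next let $|\Lambda|^{-1}\le h\le t\le\frac12$ and $k=\lceil2t/h\rceil\le3t/h$. Let $h'$ equal $2t/k$ on a uniformly random set of $k$ sites and vanish elsewhere. Since $\mathcal G1=0$, the inner product in \eqref{eq:IR} has mean at most $8t^2\mathcal G(0,0)$. As $f$ increases on $[0,\infty)$,
\[
k\big(f(h)-f(0)\big)\ge sctN-\log2-Ct^2N(1-r)^{-2}.
\]
Choose $t=c_1(1-r)^2$ with $c_1=c_1(M)$ small. For small $\delta$ we get $f(h)-f(0)\ge c_2Nh$ with $c_2=sc/6$.

Because $b_{(1,+)}^2+b_{(1,-)}^2=1$, putting $t_{xy}=t_{yx}=\epsilon\tau_3$ on all edges in direction $1$ raises $h$ by $\epsilon$. So \eqref{eq:cost} and \eqref{eq:chess} give $f'\le8N$. Finally, $Z(h)$ is a polynomial in $h$ with nonnegative coefficients, so $hf'(h)$ is nondecreasing. Splitting $\int_0^hf'$ at $c_2h/16$ yields
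\[
c_2Nh\le\tfrac12c_2Nh+hf'(h)\log(16/c_2),
\]
which is the required lower bound.
\end{proof}

\section{\texorpdfstring{$\sigma$}{sigma}-Model Estimates Imply Local Order}\label{sec:local}

The gauge action has size $N^2\beta$ per plaquette, while the effects we need to detect have size $N$. The next proposition, proved in Section \ref{sec:sigma}, overcomes this mismatch.

\begin{prop}[Gauge field estimates]\label{prop:gauge}
Let $N\ge2$ and $\beta<1/600$.

\textup{(a)} Let $F$ be a real function of $\UN(N)$-valued fields which is $K$-Lipschitz for the Hilbert--Schmidt norm. With $dQ$ the product Haar measure of $\UN(N)$,
\[
\log\int e^Fd\ym\le\int F\,dQ+100(\beta\sqrt N+1)K\sqrt{|\Lambda|}+8K^2/N .
\]

\textup{(b)} Let $F$ be a polynomial in the entries of the $Q_e^{\pm1}$, with $|F|\le1$ for all complex fields satisfying $\|Q_e^{\pm1}\|\le3$. Suppose that $F$ is unchanged by filtering at each of $k$ edges in direction $1$. Then
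\[
\Big|\int F\,d\ym\Big|\le(600\beta)^{\vartheta Nk/4}.
\]
\end{prop}

Part (a) reduces $z(\omega)$ to a variational problem on one site. For a datum $\omega$ and matrices $\Phi=(\Phi_j)_j$ on $V$, define
\[
A(\omega;\Phi)=\frac{|\det(a+\sum_ju_j\Phi_jv_j)|^2}{\prod_j\det(1+\Phi_j^*\Phi_j)} .
\]
Let $P_j$ be the orthogonal projection onto the graph of $\Phi_j$, and let the columns of $\binom{C_j}{D_j}$ be an orthonormal basis of that graph. Then $A$ is the squared modulus of the determinant of the map
\begin{equation}\label{eq:big}
(y_0,(y_j)_j)\mapsto\Big(a^*y_0-\sum_jv_j^*y_j,\ \big(C_j^*y_j+D_j^*u_j^*y_0\big)_j\Big)
\end{equation}
on $V^9$. So $A$ extends smoothly to the compact set of all $8$-tuples of projections of rank $n$. Write $\bar A(\omega)$ for its maximum. Replacing $\Phi$ by $\Phi^*$ shows $\bar A(\omega^*)=\bar A(\omega)$.

\begin{lemma}\label{lem:site}
For the datum $\omega_1$, the choice $\Phi_j=\phi\Pi_j$ maximizes $A$. Every maximizer has the form $\Phi_j=\phi J\Pi_j$, with $J\in\cK$ unitary.
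\end{lemma}

\begin{proof}
Here $a=iM\gamma_5$ and $u_j=v_j=\Pi_j$. By \eqref{eq:big}, $A$ is a constant times the determinant of the quadratic form
\[
q_P(y)=\sum_j|P_j(y_j,\Pi_jy_0)|^2
\]
on the $8n$-dimensional space $\{a^*y_0=\sum_j\Pi_jy_j\}$. Let $q_*$ be this form for $\Phi_j=\phi\Pi_j$. Put $x_\mu=\sum_{j=(\mu,\pm)}\Pi_jy_j$ and $\xi_\mu=cx_\mu+sy_0$. Then
\[
q_*=\sum_\mu|\xi_\mu|^2+\sum_j|(1-\Pi_j)y_j|^2,\qquad\sum_\mu\xi_\mu=(ca^*+4s)y_0,
\]
and $(ca^*+4s)/2$ is unitary.

Let $y$ be the complex Gaussian vector with density proportional to $e^{-q_*}$. The $\xi_\mu$ are independent and standard, so $\mathbb E y_0y_0^*=1$ and $\mathbb E\xi_\mu y_0^*=s+ca^*/4$. Since $\Pi_ja\Pi_j=0$, the vector $\Pi_jy_j=c^{-1}\Pi_j(\xi_\mu-sy_0)$ has covariance $\Pi_j$ and is uncorrelated with $\Pi_jy_0$. Thus $(y_j,\Pi_jy_0)$ has covariance $\operatorname{diag}(1,\Pi_j)$, and
\[
\Tr(q_*^{-1}q_P)=\sum_j\Tr\big(P_j\operatorname{diag}(1,\Pi_j)\big)\le8n .
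\]
The arithmetic--geometric mean inequality gives $\det q_P\le\det q_*$.

If equality holds, then $q_P=q_*$ and $P_j$ annihilates $0\oplus(1-\Pi_j)V$. Testing on a single $y_j\in(1-\Pi_j)V$ shows that $P_j$ fixes $(1-\Pi_j)V\oplus0$. The remaining parts of $P_{(\mu,+)}$ and $P_{(\mu,-)}$ add up to a projection $\left(\begin{smallmatrix}l_\mu&m_\mu^*\\m_\mu&k_\mu\end{smallmatrix}\right)$ whose blocks commute with $\gamma_\mu$. We now polarize $q_P-q_*=0$.

First take $y_0=y_0'=0$, $x=(v,-v,0,0)$ and $x'=(v',0,-v',0)$, and permute the coordinates. This gives $l_\mu=c^2$. Next allow any $y_0$, keeping $y_0'=0$. This shows that $m_\mu=m$ does not depend on $\mu$. So $m$ commutes with all $\gamma_\mu$ and is a flavor matrix.

The projection property gives $m^*m=s^2c^2$ and $k_\mu m=ms^2$. Hence $m=Jsc$ with $J$ unitary, and $k_\mu=Js^2J^*$. Using $\sum x_\mu=a^*y_0$, the rest of the identity $q_P=q_*$ reads
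\[
4(Js^2J^*-s^2)+i\gamma_5(Mm^*-mM)=0 .
\]
Both terms must vanish. The first shows that $J$ commutes with $s^2$, hence with $M$. The second then gives $J=J^*$.
\end{proof}

We also need Zirnbauer's color--flavor transformation \cite{Z}, in its fermionic form. Let $X$ be any square matrix, let $u,u'$ have $Nn$ columns, and let $v,v'$ have $Nn$ rows. Then
\begin{equation}\label{eq:CF}
\int_{\UN(N)}\det(X+uQv'-u'Q^*v)\,dQ=d_N\int\frac{\det(X+u\Phi v+u'\Phi^*v')}{\det(1+\Phi^*\Phi)^N}\,d\nu(\Phi).
\end{equation}
Here $Q$ acts on $\C^N$ and $\Phi$ on $V$, the graph of $\Phi$ is uniformly distributed under $\nu$, and $d_N^{-1}=\int\det(1+\Phi^*\Phi)^{-N}d\nu$. Restricting this integral to $\|\Phi\|\le N^{-1/2}$ shows $d_N\le CN^{n^2}$.

\begin{lemma}\label{lem:z}
\textup{(a)} Let $t_j$ be matrices on $V$ with $\sum_j\re\Tr(t_j\Pi_jm)=0$ for all $m\in\cK$, and let $K_j,K'_j$ be Hermitian. Let $\omega_r^\sigma$ be $\omega_r$ or $\omega_r^*$, modified at each $j$ by $(\sigma t_j,1+\sigma K_j,1+\sigma K_j')$. For every $\epsilon>0$ and every sufficiently small $\sigma>0$, there is $\delta>0$ such that $\beta,1/N,1-r\le\delta$ implies
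\[
\frac{z(\omega_r^\sigma)}{z(\omega_r)}\le\exp\Big(\sigma N\Big[\epsilon+\sum_j\Tr s^2\Pi_j(K_j+K_j')\Big]\Big).
\]
\textup{(b)} If $\omega_r'$ is $\omega_r$ with the label $(1,+)$ marked, then $z(\omega_r')/z(\omega_r)\le e^{-N}$ for $\beta\le\delta(M,\vartheta)$.
\end{lemma}

\begin{proof}
Since $z(\omega^*)=z(\omega)$, it is enough to treat modifications of $\omega_r$. Apply \eqref{eq:chess} to the model with $\lambda_e=0$ and $t_{xy}=t_{yx}=\phi\Pi_j$ on every edge. The gauge field decouples, and we find
\begin{equation}\label{eq:lower}
z(\omega_r)\ge A(\omega_r;(\phi\Pi_j)_j)^{N/2}.
\end{equation}
The base on the right tends to $\bar A(\omega_1)$ as $r\to1$.

For an upper bound, let $\cD$ be the periodic matrix of $\omega=\omega_r^\sigma$. For $\zeta>0$ we have $|\det\cD|\le e^F$, where $F=\frac12\log\det(\cD^*\cD+\zeta^2)$. Since $\|(\cD^*\cD+\zeta^2)^{-1}\cD^*\|\le1/(2\zeta)$, the function $F$ is Lipschitz with constant $C\sqrt{N|\Lambda|}/\zeta$.

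Up to a fixed sign, $e^{2F}$ is the determinant of $\left(\begin{smallmatrix}\cD&\zeta\\\zeta&-\cD^*\end{smallmatrix}\right)$. This is the periodic matrix of the datum on $V\oplus V$ given by
\[
\widehat\omega_\zeta=\Big(\mat a\zeta\zeta{-a^*},\ (u_j\oplus v_j^*,\ v_j\oplus u_j^*)_j\Big).
\]
Apply \eqref{eq:CF} on every edge. The determinant factors over sites, and we share each denominator between the two ends of its edge. This gives $\int e^{2F}dQ\le(CN^C\bar A(\widehat\omega_\zeta)^{N/2})^{|\Lambda|}$. By Proposition \ref{prop:gauge}(a) and Jensen's inequality,
\begin{equation}\label{eq:upper}
\frac1N\log z(\omega)\le\frac14\log\bar A(\widehat\omega_\zeta)+C\Big(\frac{\beta+N^{-1/2}}\zeta+\frac1{N\zeta^2}+\frac{\log N}N\Big).
\end{equation}

Now set $r=1$ and $\zeta=0$. At $\sigma=0$ the doubled datum is $\omega_1$ for the mass matrix $M\oplus M$. By Lemma \ref{lem:site}, its maximum is $\bar A(\omega_1)^2$. At a maximizer, the matrix in the numerator of $A$ is $S=iM\gamma_5+4\phi J$, and $\Pi_jS^{-1}\Pi_j=scJ\Pi_j$. Let $J_1,J_2\in\cK$ be the diagonal blocks of $J$. The $\sigma$-derivative of $\log A$ at this maximizer is
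\[
2\sum_j\re\Tr\big(sc\Pi_j(J_1t_j-J_2t_j^*)\big)+4\sum_j\Tr s^2\Pi_j(K_j+K_j').
\]
The first sum vanishes by hypothesis, so the derivative is the same at all maximizers. By compactness it is also the derivative of $\log\bar A$ at $\sigma=0$.

Choose $\sigma$ small, then $\zeta$ small, then $\delta$ small. Since $\bar A$ is continuous, \eqref{eq:lower} and \eqref{eq:upper} prove (a).

In (b), the determinant is filtered at $|\Lambda|/2$ edges in direction $1$. Because $\|\chi\|_1\le4^{nN}$, it is bounded by $C^{N|\Lambda|}$ when all $\|Q_e^{\pm1}\|\le3$. Proposition \ref{prop:gauge}(b) gives $z(\omega_r')\le C^N(600\beta)^{\vartheta N/8}$. On the other hand, \eqref{eq:chess} with $\lambda_e=0$ and $t_{xy}=0$ gives $z(\omega_r)\ge C^{-N}$.
\end{proof}

The last ingredient is an operator inequality on a single copy of $\cF$. Consider the Hermitian $B$ for which $\Tr BP(m)$ does not depend on $m\in\cK$. Let $\mathcal B=-\mathcal B$ be a finite set spanning this space, and put
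\[
\Omega^B=\exp\big(\sigma E(B)-\sigma N\Tr BP(0)\big).
\]

\begin{lemma}\label{lem:rigid}
Let $\Delta$ be a defect, $C_0=\sup_N\|\Delta\|$ and $\epsilon>0$. There is $\vartheta>0$ such that, for every $\sigma>0$ and all sufficiently large $N$,
\[
\Delta\le\epsilon+C_0\vartheta^{-1}\Theta+C_0e^{-\vartheta\sigma N}\sum_{B\in\mathcal B}\Omega^B .
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\vartheta\to0$, $N\to\infty$ and $\sigma N\to\infty$, and vector states satisfying $\langle\Delta\rangle>\epsilon$, $\langle\Theta\rangle\le\vartheta$ and $\langle\Omega^B\rangle\le e^{\vartheta\sigma N}$.

The operators $E(B)/N$ are bounded and have commutators of norm $O(1/N)$. Along a subsequence, their joint moments therefore converge to those of $\Tr BP$, for some random Hermitian matrix $P$. Since $0\le E(vv^*)\le N$ for unit vectors $v$, we have $0\le P\le1$.

By Markov's inequality, the event $E(B)/N>\Tr BP(0)+x$ has probability at most $e^{\sigma N(\vartheta-x)}$, which tends to $0$ for $x>0$ and $B\in\mathcal B$. Hence almost surely $P=P(m)$ for some $m\in\cK$.

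Let $E_{ab}$ and $F_{ik}$ be the images under $d\Gamma$ of the matrix units of $V\oplus V$ and of $\C^N$. Let $\mathcal N=E(1)\le2nN$. The canonical anticommutation relations give
\[
\sum_{a,b}E_{ab}E_{ba}+\sum_{i,k}F_{ik}F_{ki}=(N+2n)\mathcal N,
\]
because the normal-ordered quartic terms cancel. The second sum equals $\mathcal C+\mathcal N^2/N$. In particular $\mathcal C\le CN^2$, and so $\langle\mathcal C\rangle\le C\vartheta N^2$. Dividing the identity by $N^2$ and passing to the limit gives $\mathbb E\Tr(P-P^2)=0$.

Thus $P(m)$ is a projection, which forces $m^2=s^2c^2$. So $m=scJ$ with $J\in\cK$ unitary, and $\langle\Delta\rangle\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Apply Lemma \ref{lem:rigid} with $\epsilon/2$ to get $\vartheta$, and put $\epsilon'=\min(\vartheta,\epsilon)/2$. For neighboring edges let $\Omega_{ee'}=\exp(\sigma Y_e(\tau)-\sigma Y_{e'}(\tau))$.

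Consider a product of operators $\Theta_e$, $\Omega_e^B$ and $\Omega_{ee'}$ on disjoint edges. We claim that, for $\sigma$ small and then $\delta$ small, its $\varrho$-expectation is at most $e^{-N}$ for each factor $\Theta$, times $e^{\epsilon'\sigma N}$ for each factor $\Omega$. To see this, we bound each factor by an operator of the kind in \eqref{eq:state} and apply \eqref{eq:chess}. Different factors change disjoint sets of sites, so their contributions multiply. For $\Theta_e$ we use Lemma \ref{lem:z}(b).

For $\Omega^B_e$, write $B=\left(\begin{smallmatrix}-2K'&t^*\\t&2K\end{smallmatrix}\right)$. The condition on $B$ says that $\re\Tr(t\Pi m)=0$ for $m\in\cK$. Let $q=1+\sigma K'$ and $T=T(\sigma t,1+\sigma K,q)$. Then $TT^*=1+\sigma B+O(\sigma^2)$, and \eqref{eq:monotone} gives
\[
\Omega^B\le\exp\big(C\sigma^2N-2\sigma N\Tr s^2\Pi(K+K')\big)\,|\det q|^{2N}\,\Gamma(TT^*).
\]
Lemma \ref{lem:z}(a), applied at both ends of $e$, cancels the term linear in $\sigma$.

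For $\Omega_{ee'}$, we have $\Omega_{ee'}\le e^{C\sigma^2N}O_e(\sigma,\tau)O_{e'}(-\sigma,\tau)$. Let $x\in e$ and $x'\in e'$ be joined by an edge with label $j$. Put $t_{xx'}=-t_{x'x}=\sigma\Pi_j\tau$. Compensate by modifying the data at $j$, by $(-\sigma\Pi_j\tau,1,1)$ at $x$ and by $(\sigma\Pi_j\tau,1,1)$ at $x'$. Do the same at the other pair of endpoints. This leaves $\cD$ unchanged, and the two edges cost at most $e^{C\sigma^2N}$. All four sites now satisfy the hypothesis of Lemma \ref{lem:z}(a), because $\Tr(\Pi\tau m)=\Tr(\Pi_j\tau m)$. This proves the claim.

Finally, bound each $\Delta_e$ by Lemma \ref{lem:rigid}, and each indicator by $e^{-\epsilon\sigma N}(\Omega_{ee'}+\Omega_{e'e})$. Inequalities between positive operators on different tensor factors can be multiplied. Expanding the product, the claim bounds the expectation by
\[
\big(\epsilon/2+C_0\vartheta^{-1}e^{-N}+C_0|\mathcal B|e^{-\vartheta\sigma N/2}\big)^k\big(2e^{-\epsilon\sigma N/2}\big)^{k'},
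\]
which is at most $\epsilon^{k+k'}$ for large $N$.
\end{proof}

\section{\texorpdfstring{$\sigma$}{sigma}-Model Estimates}\label{sec:sigma}

It remains to prove Proposition \ref{prop:gauge}. Fix a direction and condition on all edges in the other directions. If $G=\UN(N)$, write each remaining variable as a phase times an element of $\SU(N)$, and condition on the phases too. As in \cite{CNS}, the remaining variables $(U_x)\in\SU(N)^\Lambda$ form independent slab $\sigma$-models. Their joint density is proportional to $e^{\beta S}$, where
\[
S(U)=N\sum_{xy}\re\Tr\big(U_xA_{xy}U_y^{-1}B_{xy}^{-1}\big).
\]
The fields $A,B$ are unitary, and each $x$ occurs in six terms. We write $\mathbb E_\beta$ for the expectation. All bounds below are uniform in $A$ and $B$.

\begin{proof}[Proof of Proposition \ref{prop:gauge}(a)]
The Ricci curvature of $\SU(N)$ is $N/2$. Along a geodesic with velocity $(X_x)$, the second derivative of the term $xy$ is at most $N(|X_x|+|X_y|)^2$ in modulus, so $|\operatorname{Hess}S|\le12N$. This is the estimate of \cite{CNS}. For $\beta\le1/48$ the Bakry--\'Emery condition thus holds with constant $N/4$. It implies (see \cite{BGL})
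\[
\operatorname{Var}_\beta(F)\le\frac4N\mathbb E_\beta|\nabla F|^2,\qquad\log\mathbb E_\beta e^F\le\mathbb E_\beta F+\frac{2K^2}N .
\]
Since $|\nabla S|\le6N\sqrt{N|\Lambda|}$, we get $|\partial_\beta\mathbb E_\beta F|=|\operatorname{Cov}_\beta(F,S)|\le24K\sqrt{N|\Lambda|}$.

Multiplying the first column of a Haar element of $\SU(N)$ by a uniform phase gives a Haar element of $\UN(N)$, at distance at most $2$. Let $F'$ be the $\UN(N)$ Haar average of $F$ over the edges in the chosen direction. We conclude that
\[
\log\mathbb E_\beta e^F\le F'+(24\beta\sqrt N+2)K\sqrt{|\Lambda|}+2K^2/N .
\]
The function $F'$ is again $K$-Lipschitz. Repeating the argument in the other three directions proves (a).
\end{proof}

Part (b) depends on cancellations, so we continue the dynamics to complex $\beta$. For $F$ holomorphic on $\mathrm{SL}(N,\C)^\Lambda$, let $\|F\|_R$ be the supremum of $|F|$ over fields with $\|U_x\|\|U_x^{-1}\|\le e^R$ for all $x$. Let $\mathcal L_0$ be $1/N$ times the Laplacian of $\SU(N)^\Lambda$. Its semigroup is a convolution, so it acts on these holomorphic functions.

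\begin{lemma}\label{lem:heat}
For $t\ge0$ we have $\|e^{t\mathcal L_0}F\|_{1+t/3}\le\|F\|_1$.
\end{lemma}

\begin{proof}
It suffices to treat one variable. Let $W$ be a standard Brownian motion in $\mathfrak{su}(N)$, let $\Xi=(UU^*)^{1/4}$, and solve the It\^o equation
\[
dU=\sqrt{2/N}\;\Xi\,dW\,\Xi^{-1}U-(1-N^{-2})U\,dt .
\]
The tensor $\sum X_\alpha\otimes X_\alpha$ commutes with $\Xi\otimes\Xi$. So the process preserves $\det U$, and its generator agrees with $\mathcal L_0$ on holomorphic functions.

Suppose that $UU^*$ has distinct eigenvalues $\lambda_i=e^{2y_i}$, and put $y_{ik}=y_i-y_k$. In an eigenbasis, the martingale part of $d(UU^*)$ has entries
\[
-2\sqrt{2/N}\,e^{y_i+y_k}\sinh(y_{ik}/2)\,dW_{ik},
\]
which vanish on the diagonal. The drift has diagonal entries $\frac2N\lambda_i\sum_k(e^{-y_{ik}}-1)$. Second-order perturbation of the eigenvalues gives
\[
dy_i=\frac1N\sum_k\Big(e^{-y_{ik}}-1+e^{-y_{ik}}\tanh\frac{y_{ik}}2\Big)dt=-\frac1N\sum_k\tanh\frac{y_{ik}}2\,dt .
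\]
This is a smooth equation, symmetric under permutations, so distinct $y_i$ stay distinct.

Let $R=\max y_i-\min y_i=\log(\|U\|\|U^{-1}\|)$. Subadditivity of $\tanh$ gives $\dot R\le-\tanh(R/2)$, which is less than $-1/3$ when $R\ge1$. So the process stays in a compact set, and $R_0\le1+t/3$ implies $R_t\le1$. It\^o's formula gives $e^{t\mathcal L_0}F(U_0)=\mathbb EF(U_t)$. The bound follows for starting points with distinct singular values, and then for all points by continuity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauge}(b)]
Condition as above in direction $1$. Then $\|F\|_1\le1$. Write $N^{-1}\nabla_xS=X_x(U)U_x$. Here $X_x$ is the traceless part of a sum of six terms $(W^{-1}-W)/2$, each $W$ of the form $U_xAU_y^{-1}B^{-1}$ with $A,B$ unitary. This formula is holomorphic in $U$, and $\|X_x\|\le12e^2<90$ on the set defining $\|\cdot\|_1$.

For $\beta\in\C$ and $t>0$ define
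\[
(\mathcal T_tF)(U)=(e^{t\mathcal L_0}F)\big((e^{t\beta X_x(U)}U_x)_x\big).
\]
If $|\beta|<1/600$, the inner map increases $\log(\|U_x\|\|U_x^{-1}\|)$ by at most $180|\beta|t<t/3$. By Lemma \ref{lem:heat}, $\mathcal T_t$ is a contraction for $\|\cdot\|_1$. Hence $\beta\mapsto(\mathcal T_{t/m}^mF)(1)$ is holomorphic and bounded by $1$ on this disc.

For real $\beta$, Chernoff's product formula shows that $\mathcal T_{t/m}^m$ converges as $m\to\infty$ to the Langevin semigroup of the $\sigma$-model. That semigroup converges to $\mathbb E_\beta$ as $t\to\infty$. By Montel's theorem, $\beta\mapsto\mathbb E_\beta F$ extends holomorphically to $|\beta|<1/600$, with modulus at most $1$.

On a tensor product of $\ell$ copies of the defining representation or its dual, the Casimir is at most $\ell(N+\ell)$. So at each filtered edge, $F$ is orthogonal to all polynomials in $U_x,\overline{U_x}$ of degree less than $\vartheta N/2$. Each term of $S^m$ has total degree $2m$. Therefore $\int FS^m\,dU=0$ for $m<\vartheta Nk/4$, and $\mathbb E_\beta F$ vanishes at $\beta=0$ to at least this order.

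The Schwarz lemma gives $|\mathbb E_\beta F|\le(600\beta)^{\vartheta Nk/4}$. Averaging over the conditioning completes the proof.
\end{proof}

\end{document}
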